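# Equidistribution of Hecke points in characteristic $p$ and over $\mathbb C_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on the special fibre of a Shimura variety of Hodge type, the Hecke translates of any point equidistribute in its central leaf for the Zariski topology. The result holds for every sequence of prime-to-$p$ Hecke operators of growing degree, uniformly over subvarieties of bounded degree. It strengthens the Chai–Oort Hecke orbit conjecture from density to equidistribution, and it proves the algebraic equidistribution conjecture of Lam and Shankar. We then determine, for every $g$, the limit measures of every point of $\mathcal A_g(\mathbb C_p)$ under the iterates of every Hecke correspondence $T_m$. The case $g=1$ is due to Herrero, Menares and Rivera-Letelier.

## 1. Introduction

Throughout, $p$ is an odd prime and $k=\overline{\mathbb F}_p$.

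Over $\mathbb C$, Hecke points equidistribute [COU]. Over $\mathbb C_p$, Herrero, Menares and Rivera-Letelier found their limit measures on the modular curve [HMR1, HMR2, HMR3]; see also [GK]. In higher dimension one must first show that Hecke points do not concentrate on subvarieties modulo $p$.

### 1.1. Characteristic $p$

Let $S$ be the geometric special fibre of the canonical integral model of a Shimura variety of Hodge type, for a group $G$ with $G^{\rm ad}$ simple over $\mathbb Q$. The level is hyperspecial at $p$, and is a sufficiently small group $K=\prod_{q\ne p}K_q$ away from $p$. Embed $S$ in projective space by a power of the Hodge bundle that is very ample on the minimal compactification. The *degree* of a locally closed subset is the sum of the degrees of the components of its closure.

For $a\in G(\mathbb A_f^p)$ put $\deg a=|KaK/K|$. Let $\tau_a(x)$ be the uniform probability measure on the $\deg a$ Hecke translates of $x$, counted with multiplicity. It is supported on the *central leaf* $\mathcal C(x)$, the locus where the $p$-divisible group with $G$-structure is isomorphic to that of $x$.

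The best previous results are the following.

* The union of all the Hecke translates of $x$ is dense in $\mathcal C(x)$. This is the Hecke orbit conjecture. It was proved by Chai for ordinary points of $\mathcal A_g$ [Ch1], by Chai–Oort for $\mathcal A_g$, and by D'Addezio–van Hoften in general [DvH].
* Using a notion of equidistribution due to Mazur, Lam and Shankar conjectured the following [LS, Conjecture 1.5]. If $Y\subset S$ has positive dimension and meets the ordinary locus, then the least degree of a hypersurface containing $\tau_a(Y)$ tends to infinity with $\deg a$. They proved this for curves with big monodromy.
* Equidistribution is known in certain basic strata [Kr], where the leaves are finite.

**Theorem A.** *For every $x\in S(k)$ and every $D$,*
$$\sup_Z\ \tau_a(x)(Z)\longrightarrow 0\qquad\text{as }\deg a\to\infty,$$
*where $Z$ runs over the nowhere dense closed subsets of $\mathcal C(x)$ of degree at most $D$.*

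**Corollary.** *The Lam–Shankar conjecture holds for $S$. It holds even when $Y$ is a single ordinary point.*

Indeed, the leaf of an ordinary point $x\in Y$ is open in $S$. So a hypersurface of $S$ of bounded degree contains only a vanishing proportion of $\tau_a(x)$.

At a fixed prime we obtain a power saving.

**Theorem B.** *Suppose $G^{\rm ad}$ is absolutely simple of rank at least $2$. Let $\ell\neq p$ be a prime at which $G$ is split and $K_\ell$ is hyperspecial. There are $\delta=\delta(G)>0$ and $c>0$ such that*
$$\tau_a(x)(Z)\le c\,\deg Z\,(\deg a)^{-\delta}$$
*for all $x\in S(k)$, all $a\in G(\mathbb Q_\ell)$ and all nowhere dense closed $Z\subset\mathcal C(x)$.*

### 1.2. Over $\mathbb C_p$

Let $\mathcal A_g^{\rm an}$ be the Berkovich space over $\mathbb C_p$ of the moduli space of principally polarized abelian varieties. Its *Gauss point* is the unique point that reduces to the generic point of $\mathcal A_{g,k}$.

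A *Hecke operator $\tau$ of multiplier $n$* sends $x=(A,\lambda)$ to the uniform measure on the quotients $A/H$, where $H\subset A[n]$ runs over the maximal isotropic subgroups of a given isomorphism type. These are the double coset operators. The classical operator $T_n$ averages over all maximal isotropic $H$. If $\ell^s\,\|\,n$, the $\ell$-part of $H$ is
$$\bigoplus_{i=1}^g\big(\mathbb Z/\ell^{e_i}\oplus\mathbb Z/\ell^{s-e_i}\big),\qquad s\ge e_1\ge\dots\ge e_g\ge s/2 .$$
Put $\operatorname{gap}_\ell(\tau)=2e_g-s$.

Let $x$ have good reduction, and let $u\in\mathbb Z_p^\times/(\mathbb Z_p^\times)^2$. In §7 we define a probability measure $\mu_{x,u}$.

* If the reduction is not supersingular, $\mu_{x,u}$ is a Dirac mass. It sits at the unique point of $\mathcal A_g^{\rm an}$ that has polarized $p$-divisible group $(A[p^\infty],u\lambda)$ and reduces to the generic point of a leaf. For ordinary reduction this is the Gauss point.
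* If the reduction is supersingular, $\mu_{x,u}$ is the image of a Haar measure, and is supported on a compact subset of $\mathcal A_g(\mathbb C_p)$.

**Theorem C.** *Let $x\in\mathcal A_g(\mathbb C_p)$ have good reduction, and let $\tau_n$ be Hecke operators.*

1. *If $\operatorname{gap}_p(\tau_n)\to\infty$, then $\tau_n(x)\to\delta_{\rm Gauss}$ weakly.*
2. *If the multipliers are prime to $p$ and of class $u$, and $\deg\tau_n\to\infty$, then $\tau_n(x)\to\mu_{x,u}$ weakly.*

*In particular, $T_n(x)\to\delta_{\rm Gauss}$ as $v_p(n)\to\infty$, and $T_n(x)\to\mu_{x,u}$ as $n\to\infty$ in the class $u$.*

For arbitrary $x$, let $B$ be the abelian part of its Raynaud extension, and let $r$ be the toric rank. Put $x^\natural=B\times E_0^r$, where $E_0$ is an elliptic curve with good ordinary reduction. Thus $x^\natural=x$ if $x$ has good reduction.

**Theorem D.** *Let $x\in\mathcal A_g(\mathbb C_p)$ be any point, let $m\ge2$, and let $j\to\infty$.*

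1. *If $p\mid m$, then $T_m^j(x)\to\delta_{\rm Gauss}$.*
2. *If $p\nmid m$, then $T_m^{2j}(x)\to\mu_{x^\natural,1}$ and $T_m^{2j+1}(x)\to\mu_{x^\natural,m}$.*
3. *Suppose $p\nmid m$, $g\ge2$, and $x$ has good, non-supersingular reduction. Then the mass of $T_m^j(x)$ outside any neighbourhood of the limit point is $O(\rho^j)$, with $\rho=\rho(g,m)<1$.*

Dirac limits away from the Gauss point do not occur for $g=1$. We do not treat $p=2$, nor arbitrary sequences of operators at points of bad reduction.

### 1.3. Method

Fix a suitable prime $\ell$. If the operators are trivial at $\ell$, their limit measure on the $\ell$-adic tower is invariant under a group of self-isogenies of $x$. Poincaré recurrence then shows that a subvariety of positive mass either carries an extra endomorphism or is Hecke stable. A local count excludes the first case. The Hecke orbit theorem, which is an input to our proof, handles the second. If the operators are unbounded at $\ell$, we use a unitary representation on the space of subvarieties and induct on dimension.

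The use of stabilizers and monodromy goes back to Chai [Ch1, Ch2]. The finiteness trick at the end of Proposition 5.1 is taken from [LS]. The lifting in §7 is the one that describes fibres of the Hodge–Tate period map in [CS]. The use of unipotent invariance in §8 follows [EO], and the unipotent action itself appears in [Ho].

## 2. Notation and quoted results

Fix a Hodge embedding $G\subset\mathrm{GSp}(V)$ and a self-dual lattice $\Lambda\subset V$ stable under the level group. We obtain a principally polarized abelian scheme $A\to S$ whose classifying map has finite fibres. Write $\mathfrak g=\operatorname{Lie}G$ and $\Lambda^p=\Lambda\otimes\widehat{\mathbb Z}^p$.

Let $S_\infty\to S$ be the $K$-torsor of infinite prime-to-$p$ level. Put $S_q=S_\infty/K^q$, where $K^q=\prod_{q'\ne p,q}K_{q'}$. The groups $G(\mathbb A_f^p)$ and $G(\mathbb Q_q)$ act on the right on $S_\infty$ and $S_q$. The towers and actions are defined over a finite field. We write $\pi$ for all projections to $S$.

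A geometric point $\tilde x$ of $S_\infty$ identifies the prime-to-$p$ Tate module of $A_x$ with $\Lambda^p$. Then $A_{\tilde xh}$ is the isogenous variety with Tate module $h\Lambda^p$. The measure $\tau_a(x)$ is the law of $\pi(\tilde x\kappa a)$ for Haar-random $\kappa\in K$. Put $\tau_af(x)=\int f\,d\tau_a(x)$.

A subset of $S$ is *$H$-stable* if its preimage in $S_\infty$ is. A *local factor* $G_\lambda$ at $q\ne p$ is the group of $\mathbb Q_q$-points of an isotropic simple factor of $G^{\rm sc}_{\mathbb Q_q}$. We write $a\to\infty$ if $a$ leaves every compact subset of $G^{\rm ad}(\mathbb A_f^p)$. This holds when $\deg a\to\infty$.

**(Q1) Leaves.** A leaf $\mathcal C$ is locally closed, smooth and equidimensional, and it is finite if it is basic [SZ, §4]. A nonempty closed $G(\mathbb A_f^p)$-stable subset of $\mathcal C$ equals $\mathcal C$ [DvH, Theorem I].

Theorems A and B are vacuous for finite leaves. In §§2–6 we therefore fix a non-basic leaf $\mathcal C$.

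**(Q2) Self-isogenies** [Ki, §2.1, Theorem 2.2.3, Corollaries 2.3.1–2.3.2]. Let $\tilde x$ lie over $x\in\mathcal C(k)$. Let $\gamma$ be the Frobenius of $A_x$ over a sufficiently large finite field; it is central in $\operatorname{End}^0(A_x)$. There is a connected reductive $\mathbb Q$-group $I$ of self-quasi-isogenies of $A_x$ with these properties.

* For $q\ne p$, the group $I_{\mathbb Q_q}$ is the centralizer in $G_{\mathbb Q_q}$ of $\gamma$, and of every positive power of $\gamma$.
* For some compact open $U_p\subset I(\mathbb Q_p)$, the group $I(\mathbb Q)\cap U_p$ fixes $\tilde x$.
* Up to isogeny, $x$ lifts to a special point. Hence there are a maximal torus $T\subset G$ and $h_0\in G(\mathbb A_f^p)$ such that the algebra $E\subset\operatorname{End}(V)$ spanned by $T(\mathbb Q)$ embeds in $\operatorname{End}^0(A_x)$, with $e$ acting on the Tate module as $h_0^{-1}eh_0$. This identifies $T$ with a maximal torus of $I$.

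In particular $\gamma\in T(\mathbb Q)$. No power of $\gamma$ is central in $G$, because $x$ is not basic. Since $G^{\rm ad}$ is $\mathbb Q$-simple, $\log\gamma$ has a nonzero component in every simple factor of $\mathfrak g_{\mathbb Q_q}$.

Let $\Gamma_q\subset I(\mathbb Q_q)$ consist of the $q$-components of those elements of $I(\mathbb Q)$ that lie in $U_pK^q$ away from $q$. It fixes the image of $\tilde x$ in $S_q$. By finiteness of class numbers, $\Gamma_q$ is cocompact in $I(\mathbb Q_q)$. Likewise $\Gamma_q\cap T'(\mathbb Q_q)$ is cocompact in $T'(\mathbb Q_q)$ for each $\mathbb Q$-torus $T'\subset I$.

**(Q3) Monodromy.** Let $\Omega\supset k$ be algebraically closed, and let $\tilde z$ be a scheme point of $S_{q,\Omega}$ over $z\in S_\Omega$. By $\dim z$ and $\deg z$ we mean those of the closure of $z$. The stabilizer of $\tilde z$ in $K_q$ is the geometric monodromy group; let $\mathfrak m^0(\tilde z)$ be its Lie algebra. For $\Omega=k$, let $\mathfrak m(\tilde z)$ be the Lie algebra of the arithmetic monodromy group over a finite field of definition. Both are $G(\mathbb Q_q)$-equivariant in $\tilde z$. For $\Omega=k$ the following hold.

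* The $\mathfrak m$-module $V_{\mathbb Q_q}$ is semisimple, with commutant $\operatorname{End}(A_{\bar z})\otimes\mathbb Q_q$ (Tate, Zarhin, Mori; see [MB, Ch. XII]).
* The algebra $\mathfrak m^0$ is semisimple, hence equal to $[\mathfrak m,\mathfrak m]$ [De, 1.3.9]. Its dimension is independent of $q$ [DA].

We call $z$ *big* if $\mathfrak m^0=\mathfrak g^{\rm der}$, or equivalently if $\mathfrak m\supset\mathfrak g^{\rm der}$.

**(Q4) Degrees.** The transition maps and Hecke maps of the tower extend to finite maps of minimal compactifications, compatibly with the ample Hodge bundles [FC, Ch. V], [MP].

Let $P_j$ be the set of $j$-dimensional points of $\mathcal C_\Omega$. Define a measure $\mathsf m$ on its preimage in $S_{\infty,\Omega}$ as follows: the fibre over a point $z'$ of level $K'\subset K$ has mass $\deg z'/[K:K']$. The projection formula makes this consistent. By (Q4) and unimodularity, $\mathsf m$ is $G(\mathbb A_f^p)$-invariant.

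## 3. Two lemmas

**Lemma 3.1.** *Suppose $e\in E$ does not commute with $G$. Then, as $a\to\infty$,*
$$\sup_{h\in G(\mathbb A_f^p)}\operatorname{vol}\{\kappa\in K:\ e\text{ preserves }h\kappa a\Lambda^p\}\longrightarrow0 .$$

*Proof.* Take sequences $a_n\to\infty$ and $h_n$. We may pass to subsequences.

Let $L$ be a number field splitting $T$. Decompose the commutant of the centre of $G$ in $\operatorname{End}(V_L)$ into irreducible representations of $G^{\rm ad}_L$. Since $e$ is rational and $G^{\rm ad}$ is $\mathbb Q$-simple, no simple factor fixes $e$. So the summands in which $e$ has a nonzero component together form a faithful representation. Along a subsequence, $a_n\to\infty$ in $\mathrm{SL}(W)(\mathbb A_{L,f}^p)$ for one such summand $W$. Let $w\ne0$ be the component of $e$ in $W$. A lattice in $W$ defines norms $\|\cdot\|_v$ at the finite places of $L$.

The vector $w$ is fixed by a maximal torus, so its orbit is closed. Hence some homogeneous invariant polynomial of positive degree is nonzero at $w$. There are therefore constants $c_v\geq1$, almost all equal to $1$, such that:

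* $\|h^{-1}w\|_v\ge c_v^{-1}$ for every $h$;
* $\|h^{-1}w\|_v\le c_v$ whenever $e$ preserves $h\Lambda^p$.

Rescale $a_n^{-1}\in\operatorname{End}(W_v)$ and $h_n^{-1}w$ to elements $P_n$ and $w_n$ of norm $1$. Every $\kappa$ in the set of the lemma satisfies
$$\|P_n\kappa^{-1}w_n\|_v\le c_v^2/\|a_n^{-1}\|_v .$$
After passing to a subsequence, we are in one of two cases.

*Case 1: $\|a_n^{-1}\|_v\to\infty$ at a fixed place $v\mid q$.* We may assume $P_n\to P\neq0$ and $w_n\to w_\infty\ne0$. By irreducibility, the regular function $\kappa\mapsto P\kappa^{-1}w_\infty$ is nonzero. Its zero set in $K_q$ is therefore null. Our sets eventually lie over any given neighbourhood of this zero set.

*Case 2: $\|a_n^{-1}\|_{v_n}>1$ at places $v_n\mid q_n$ with $q_n\to\infty$.* For large $n$ we have $K_{q_n}=G(\mathbb Z_{q_n})$, and $W$ is absolutely irreducible modulo $v_n$. The reduction of $\kappa$ is then a zero of a nonzero regular function of bounded degree on $G_{\overline{\mathbb F}_{q_n}}$. Such zeros make up a proportion $O(1/q_n)$ of $G(\mathbb F_{q_n})$. ∎

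**Lemma 3.2.** *Let $G_\lambda$ be a local factor at $q$, and let $\tilde z\in S_{q,\Omega}$. Suppose that $\mathfrak m^0(\tilde z)\supset\operatorname{Lie}G_\lambda$, and that the stabilizer of $\tilde z$ in $G(\mathbb Q_q)$ has unbounded image in the adjoint group of $G_\lambda$. Then $\{z\}$ is $G_\lambda$-stable.*

*Proof.* The stabilizer $H$ of $\tilde z$ in $G_\lambda$ is open, and it is normalized by the stabilizer in $G(\mathbb Q_q)$. If $H$ were compact, the latter group would preserve the lattice spanned by $\log H$, contrary to hypothesis. A noncompact open subgroup of $G_\lambda$ is all of $G_\lambda$, by a theorem of Tits [Pr]. So $G_\lambda$ fixes $\tilde z$. By normality it fixes every point of $\tilde zK_q$. ∎

## 4. Limit measures

Fix $x\in\mathcal C(k)$ and use the notation of (Q2). Choose maximal $\mathbb Q$-tori $T_1=T,\dots,T_r$ that generate $I$. Call a prime $\ell\ne p$ *auxiliary for $x$* if $K_\ell$ is hyperspecial and all the $T_i$ split at $\ell$. There are infinitely many such primes, and $G$ is split at each. Fix one, and view the $T_i$ inside $G_{\mathbb Q_\ell}$ through $I$.

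By cocompactness we can choose $t_i\in\Gamma_\ell\cap T_i(\mathbb Q_\ell)$ at which distinct weights of $T_i$ on $\bigwedge^*\mathfrak g$ have distinct absolute values.

Let $a_n\to\infty$, with $a_{n,\ell}=1$ for all $n$. Let $\tilde\mu_n$ be the law of the point $\tilde x\kappa a_n\in S_\ell$ for Haar-random $\kappa\in K^\ell$. It projects to $\tau_{a_n}(x)$. It is also $\Gamma_\ell$-invariant. Indeed, if $t=t_\ell t^\ell$ fixes $\tilde x$ and $t^\ell\in K^\ell$, then
$$\tilde x\kappa a_nt_\ell=\tilde x\,(t^\ell)^{-1}\kappa a_n .$$

Fix a nonprincipal ultrafilter $\mathcal U$, and let $\Omega$ be the corresponding ultrapower of $k$. A constructible subset $Y$ of $S_{\ell,\Omega}$ comes from a finite level, where it is an ultraproduct of constructible sets $Y_n$ over $k$. Put
$$\tilde\mu_\Omega(Y)=\lim_{\mathcal U}\tilde\mu_n(Y_n).$$
The constructible topology is profinite, so this defines a $\Gamma_\ell$-invariant Radon probability measure. Let $\tilde\mu$, $\mu_\Omega$ and $\mu$ be its images on $S_\ell$, $S_\Omega$ and $S$.

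The measures $\mu_\Omega$ and $\mu$ are carried by the leaf, and they are purely atomic. To see the latter, note that in any nonempty set of points, a point of least dimension is isolated for the constructible topology. So the nonatomic part has empty support.

**Proposition 4.1.** *Every atom of $\mu$ is big.*

*Proof.* Suppose $z$ is an atom that is not big.

*Step 1: $I$ normalizes $\mathfrak m(\tilde z)$ for almost every $\tilde z$ over $z$.* The fibre $\pi^{-1}(z)$ is a compact metrizable set of positive measure, and $\mathfrak m$ is continuous on it. By Poincaré recurrence, almost every point of the fibre returns to the fibre arbitrarily close to itself under large powers of $t_i$. So the line $\det\mathfrak m(\tilde z)\subset\bigwedge^*\mathfrak g$ is recurrent under $t_i$. By the choice of $t_i$, it lies in a weight space of $T_i$. Hence each $T_i$ normalizes $\mathfrak m(\tilde z)$, and so does $I$.

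*Step 2: passage to Hecke points.* Let $Z$ be the smooth locus of the closure of $z$. Each $\tilde y\in\pi^{-1}(Z)$ is a specialization of a unique point $\tilde z(\tilde y)$ over $z$, and this point depends continuously on $\tilde y$.

If $\tilde y$ lies in the support of $\tilde\mu_n$, then a power of its Frobenius acts on $V_{\mathbb Q_\ell}$ as a power of $\gamma$. So $\mathfrak m(\tilde z(\tilde y))$ lies in the compact set
$$\mathcal M=\{\mathfrak m(\tilde z):\ \pi(\tilde z)=z,\ \log\gamma\in\mathfrak m(\tilde z)\}.$$

We claim that any $\mathfrak m_0\in\mathcal M$ normalized by $I$ is isolated in $\mathcal M$. Put $X=\log\gamma$. Let $\mathfrak n$ be the normalizer of $\mathfrak m_0$ in $\mathfrak g$, and let $\mathfrak c$ be an $\operatorname{ad}X$-stable complement to $\mathfrak n$. The map $\operatorname{ad}X$ is invertible on $\mathfrak c$, because its kernel $\operatorname{Lie}I$ lies in $\mathfrak n$. Nearby conjugates of $\mathfrak m_0$ have the form $\operatorname{Ad}(\exp Y)\mathfrak m_0$ with $Y\in\mathfrak c$ small. If such a conjugate contains $X$, then $\|[X,Y]\|=O(\|Y\|^2)$, and so $Y=0$. This proves the claim.

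The set $\pi^{-1}(Z)$ is open and closed in the constructible topology. So the images in $\mathcal M$ of the measures $\tilde\mu_n|_{\pi^{-1}(Z)}$ converge along $\mathcal U$ to the image of $\tilde\mu|_{\pi^{-1}(Z)}$. By Step 1 and the claim, there is an algebra $\mathfrak m_0=\mathfrak m(\tilde z_0)\in\mathcal M$, normalized by $I$, with
$$\lim_{\mathcal U}\ \tilde\mu_n\{\tilde y\in\pi^{-1}(Z):\mathfrak m(\tilde z(\tilde y))=\mathfrak m_0\}>0.\tag{1}$$

*Step 3: an extra endomorphism.* Let $N$ be the connected normalizer of $\mathfrak m_0$ in $G_{\mathbb Q_\ell}$. By semisimplicity in (Q3), $\mathfrak n$ is the sum of $\mathfrak m_0$ and its centralizer, and $N$ is reductive. It contains $T$. It is a proper subgroup, since an ideal containing $\log\gamma$ contains $\mathfrak g^{\rm der}$.

By the theorem of Borel and de Siebenthal, a connected reductive subgroup of maximal rank is the connected centralizer of its centre. So the centre of $N(\overline{\mathbb Q}_\ell)$ contains an element $s$ that is not central in $G$. As $s$ commutes with $\mathfrak m_0$, (Q3) lets us write
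$$s=\sum_i c_ie_i,\qquad e_i\in\operatorname{End}(A_{\bar z}),$$
with $c_i\in\overline{\mathbb Q}_\ell$ linearly independent over $\mathbb Q$. Some $e_i$, say $e_1$, does not commute with $G$.

Let $\tilde y=\tilde x\kappa a_n$ lie in the set (1). Then $\tilde z(\tilde y)=\tilde z_0\kappa'$, where $\kappa'\in K_\ell$ normalizes $\mathfrak m_0$. Specialization gives a ring embedding
$$\operatorname{End}(A_{\bar z})\to\operatorname{End}(A_y)\subset\operatorname{End}^0(A_x),$$
which on $\ell$-adic matrices is conjugation by $\kappa'$. The image of $s$ is central in $N$, so it lies in $T(\overline{\mathbb Q}_\ell)\subset E\otimes\overline{\mathbb Q}_\ell$. Since the $c_i$ are independent, the image $e$ of $e_1$ lies in $E$.

This element $e$ does not commute with $G$, and it preserves $h_0\kappa a_n\Lambda^p$. It is also a root of the minimal polynomial of $e_1$. As $E$ is a product of number fields, there are only finitely many such $e$. So (1) contradicts Lemma 3.1. ∎

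## 5. Operators that are trivial at an auxiliary prime

We first extend (Q1) to a single local factor. Compare [DvH, §7.6].

**Proposition 5.1.** *Let $G_\lambda$ be a local factor. Every nonempty closed $G_\lambda$-stable subset $Y$ of $\mathcal C$, or of $\mathcal C_\Omega$, has dimension $\dim\mathcal C$.*

*Proof.* The group $G_\lambda$ is compactly generated, so stability can be tested on finitely many Hecke correspondences. By Łoś's theorem it therefore suffices to work over $k$. We may take $Y$ minimal. Its singular locus is stable, so $Y$ is smooth.

Let $Y_\infty\subset S_\infty$ be the preimage of $Y$, and let $t\in G(\mathbb A_f^p)$. The set $Y_\infty\cap Y_\infty t$ is closed, is $G_\lambda$-stable, and comes from a finite level. Its boundary in $Y_\infty$ projects to a closed, stable, nowhere dense subset of $Y$, which is empty by minimality. So $Y_\infty\cap Y_\infty t$ is open in $Y_\infty$, and similarly in $Y_\infty t$. It follows that:

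$(*)$ *If $t\in G(\mathbb Q_q)$ fixes a point $\tilde y\in S_q(k)$ over $Y$, then $t$ fixes the generic point of the component of $\pi^{-1}(Y)$ through $\tilde y$.*

Take $x\in Y(k)$, a sequence $a_n\to\infty$ in $G_\lambda$, and an auxiliary prime for $x$ different from the prime of $G_\lambda$. Proposition 4.1 shows that $Y$ contains a big point. Hence the generic point $z$ of some component $Y_0$ of $Y$ is big.

Let $q\ne p$ be any prime. The arithmetic monodromy group of $Y_0$ has open image in $G^{\rm ad}(\mathbb Q_q)$. The regular elements of maximally split maximal tori form an open set that meets every open subgroup. By Chebotarev's theorem, some $y\in Y_0(k)$ has its Frobenius in such a torus. By (Q2), the group $\Gamma_q$ attached to $y$ is then unbounded in every isotropic adjoint factor. By $(*)$ and Lemma 3.2, the set $\{z\}$ is stable under every local factor at $q$.

Let $G^+$ be the image of $G^{\rm sc}(\mathbb A_f^p)$. Over all primes there are only finitely many anisotropic simple factors, and they are compact. So $\pi^{-1}(z)G^+=\pi^{-1}(F)$ for a finite set $F$ of points of dimension $\dim z$.

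The subgroup $G^+K$ contains all commutators, so it is normal in $G(\mathbb A_f^p)$. Hence for each $h$ we have $\pi^{-1}(F)h=\pi^{-1}(F_h)$ for some set $F_h$. By invariance of $\mathsf m$, the closure of $F_h$ has the same degree as the closure of $F$. It is also defined over the same finite field. There are only finitely many such subvarieties, so the whole Hecke orbit of $z$ is finite. Its closure is $\mathcal C$ by (Q1), and therefore $\dim z=\dim\mathcal C$. ∎

**Proposition 5.2.** *In the setting of §4, every atom $z$ of $\mu_\Omega$ has dimension $\dim\mathcal C$. Consequently $\tau_{a_n}(x)(Z_n)\to0$ for any nowhere dense closed sets $Z_n\subset\mathcal C$ of bounded degree.*

*Proof.* *Step 1: $\dim z>0$.* The two projections of a Hecke correspondence are étale of the same degree. So $\tau_a(x)\{y\}=\tau_{a^{-1}}(y)\{x\}$. Write $y=\pi(\tilde xh)$. If $\pi(\tilde xh\kappa a^{-1})=x$, then the central endomorphism $\gamma\in E$ preserves $h_0h\kappa a^{-1}\Lambda^p$. Lemma 3.1 gives $\sup_y\tau_{a_n}(x)\{y\}\to0$. So no closed point of $S_\Omega$ is an atom.

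*Step 2: $\mathfrak m^0(\tilde z)$ is an ideal of $\mathfrak g^{\rm der}$.* The image $z_0$ of $z$ in $S$ is an atom of $\mu$, so it is big. The closure of $z$ is defined over a finitely generated field $L/k$. The absolute Galois group of $L(z)$ has open image in that of $k(z_0)$. It contains the Galois group of $\bar L(z)$ as a normal subgroup, and the image of that subgroup is the geometric monodromy group of $z$.

*Step 3: this ideal is nonzero.* Otherwise all the $\ell$-power torsion of $A_z$ is rational over a finite extension of $\Omega(z)$. By the Lang–Néron theorem, $A_{\bar z}$ is then isogenous to an abelian variety $B$ defined over $\Omega$. Spreading out, we find infinitely many $y\in\mathcal C(\Omega)$ with an isogeny $B\to A_y$ of one fixed degree.

All the groups $A_y[p^\infty]$ are isomorphic to a single $\mathbb X$, and $\operatorname{Hom}(B[p^\infty],\mathbb X)$ is a finitely generated $\mathbb Z_p$-module. The kernel of an isogeny of degree $p^s$ in this module depends only on its class modulo $p^s$. So only finitely many kernels occur, and hence only finitely many $A_y$. Each has finitely many principal polarizations up to isomorphism. This contradicts the finiteness of the fibres of the classifying map.

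*Step 4.* Thus $\mathfrak m^0(\tilde z)\supset\operatorname{Lie}G_\lambda$ for some local factor $G_\lambda$ at $\ell$. By Poincaré recurrence, we may choose $\tilde z$ with $\tilde zt_1^n\in\tilde zK_\ell$ for infinitely many $n$. The stabilizer of $\tilde z$ is then unbounded in every adjoint factor. By Lemma 3.2, the closure of $z$ is $G_\lambda$-stable. Proposition 5.1 gives $\dim z=\dim\mathcal C$.

Finally, sets $Z_n$ of bounded degree are cut out by equations of bounded degree. Their ultraproduct is a nowhere dense closed subset of $\mathcal C_\Omega$, so it has $\mu_\Omega$-measure zero. This holds for every $\mathcal U$. ∎

## 6. Operators that are unbounded at one prime

Let $\ell\neq p$ be a prime at which $G$ is split and $K_\ell$ is hyperspecial. For a dominant cocharacter $\alpha$, write $\tau_\alpha=\tau_{\alpha(\ell)}$ and $|\alpha|=\deg\alpha(\ell)$. Every Hecke operator at $\ell$ has this form. We have $|\alpha|\asymp\ell^{\langle2\rho_G,\alpha\rangle}$, where $2\rho_G$ is the sum of the positive roots. The double coset of $\alpha+\beta$ occurs in the product of those of $\alpha$ and $\beta$. So there is a constant $c_0$ with
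$$\tau_{\alpha+\beta}f\le c_0\,\tau_\alpha\tau_\beta f\qquad(f\ge0).\tag{2}$$

For $j<\dim\mathcal C$, consider the unitary representation $\mathcal H_j=L^2(\pi^{-1}P_j,\mathsf m)$, formed over $k$ or over $\Omega$. Its $K$-fixed vectors are functions on $P_j$, with norm
$$\|f\|_j^2=\sum_{z\in P_j}|f(z)|^2\deg z .$$

**Lemma 6.1.** *No local factor $G_\lambda$ fixes a nonzero vector of $\mathcal H_j$.*

*Proof.* If $f\neq0$ is fixed, the $K$-average of $|f|^2$ is a nonzero, summable, $G_\lambda$-invariant function on $P_j$. One of its level sets is finite, nonempty and stable. The closure of this set contradicts Proposition 5.1. ∎

**Lemma 6.2.** *Let $Z\subset\mathcal C$ be closed, with $\dim Z\le j$ and $\deg Z\le D$. For each dominant $\beta$ there is a closed $Z'\subset\mathcal C$, with $\dim Z'<j$ and $\deg Z'\le(|\beta|D)^2$, such that*
$$\tau_\beta1_Z\le\|\tau_\beta1_Z\|_j+1_{Z'}\quad\text{on }\mathcal C(k).$$

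*Proof.* Let $p_1,p_2$ be the two finite étale projections of the correspondence. Write $Z=Z_1\cup Z_2$, where $Z_1$ is the union of the $j$-dimensional components and $Z_2$ is the union of the others. Put $Y_i=p_1p_2^{-1}(Z_i)$. Then $\deg Y_i\le|\beta|\deg Z_i$.

The set $p_2^{-1}(Z_1)$ is a union of components of $p_1^{-1}(Y_1)$. So $\tau_\beta1_{Z_1}$ is locally constant on the smooth locus of $Y_1$. There it equals its value at a generic point, which is at most $\|\tau_\beta1_Z\|_j$. It vanishes off $Y_1$.

The singular locus of $Y_1$ lies in a hypersurface of degree $\deg Y_1-1$ that contains no component of $Y_1$. To find one, project $Y_1$ generically to $\mathbb P^{j+1}$ and differentiate the equation of the image. Let $Z'$ be the union of $Y_2$ and this hypersurface section of $Y_1$. ∎

Combining this with (2), we obtain, whenever $\alpha-\beta$ is dominant,
$$\tau_\alpha1_Z\le c_0\|\tau_\beta1_Z\|_j+c_0\,\tau_{\alpha-\beta}1_{Z'}.\tag{3}$$

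**Proposition 6.3.** *As $|\alpha|\to\infty$, we have $\tau_\alpha(y)(Z)\to0$, uniformly in $y\in\mathcal C(k)$ and in nowhere dense closed $Z\subset\mathcal C$ of degree at most $D$.*

*Proof.* We induct on an upper bound $j$ for $\dim Z$, starting from the empty set. Take a sequence $\alpha_n$ with $|\alpha_n|\to\infty$. Along a subsequence, some simple root tends to infinity on $\alpha_n$. Let $\beta$ be a cocharacter that is a positive multiple of the corresponding fundamental coweight. For each $i$, the cocharacter $\alpha_n-i\beta$ is dominant for large $n$. By (3) and the induction hypothesis, it suffices to show that
$$\sup_Z\|\tau_{i\beta}1_Z\|_j\to0\qquad(i\to\infty).$$

Suppose instead that $\|\tau_{i_n\beta}1_{Z_n}\|_j\ge\varepsilon$ with $i_n\to\infty$. Hecke operators are contractions, so (2) gives $\|\tau_{i\beta}1_{Z_n}\|_j\ge\varepsilon/c_0$ for $i\le i_n$. The ultraproduct $Z\subset\mathcal C_\Omega$ of the $Z_n$ then satisfies $\|\tau_{i\beta}1_Z\|_j\ge\varepsilon/c_0$ for every $i$. On the other hand, with $b=\beta(\ell)$,
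$$\|\tau_{i\beta}1_Z\|_j^2=\int_{K_\ell}\langle b^{-i}\kappa b^i\cdot1_Z,\,1_Z\rangle\,d\kappa .$$
For $\kappa$ outside a proper parabolic subgroup, $b^{-i}\kappa b^i\to\infty$ modulo the centre. By Lemma 6.1 and the Howe–Moore theorem [HM], the integrand tends to $0$ almost everywhere. Dominated convergence gives a contradiction. ∎

**Proof of Theorem A.** Suppose $\tau_{a_n}(x)(Z_n)\ge\varepsilon$, where $\deg a_n\to\infty$ and $\deg Z_n\le D$. Let $\ell$ be auxiliary for $x$, and write $\tau_{a_n}=\tau_{a_n^\ell}\tau_{\alpha_n}$ with $a_n^\ell$ trivial at $\ell$.

By Proposition 6.3, $|\alpha_n|$ is bounded. Hence $a_n^\ell\to\infty$. Moreover, the functions $\tau_{\alpha_n}1_{Z_n}$ are supported on nowhere dense closed sets of bounded degree. This contradicts Proposition 5.2. ∎

**Proof of Theorem B.** In rank at least $2$, Oh's bound [Oh, Theorem 1.1] gives $\theta=\theta(G)>0$ such that $\|\tau_\beta\|\ll|\beta|^{-\theta}$ in every unitary representation of $G(\mathbb Q_\ell)$ without $G^{\rm sc}(\mathbb Q_\ell)$-fixed vectors. By Lemma 6.1,
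$$\|\tau_\beta1_Z\|_j\ll|\beta|^{-\theta}D^{1/2}.$$

Suppose inductively that $\tau_\alpha1_{Z'}\ll(\deg Z')^M|\alpha|^{-\delta}$ whenever $\dim Z'<j$. Given $\eta\in(0,1)$, choose $\beta$ so that $\beta$ and $\alpha-\beta$ are dominant and $|\beta|\asymp|\alpha|^\eta$. Then (3) gives
$$\tau_\alpha1_Z\ll D^{1/2}|\alpha|^{-\theta\eta}+D^{2M}|\alpha|^{2M\eta-(1-\eta)\delta}.$$
For small $\eta$, this is a bound of the same shape in dimension $j$. No constant depends on the leaf. Finally $\tau_\alpha1_Z\le1$, so taking a root reduces the exponent of $D$ to $1$. ∎

## 7. Good reduction and operators prime to $p$

From now on $G=\mathrm{GSp}_{2g}$. We add a level structure $N\ge3$ prime to $p$. A Hecke measure of level one is an average of images of Hecke measures of level $N$, so nothing is lost. Let $\mathcal A$ be a connected component of the moduli scheme of level $N$ over $W(k)$. Write $\mathcal O=\mathcal O_{\mathbb C_p}$.

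Let $x=(A,\lambda)\in\mathcal A(\mathcal O)$. Put $\mathcal X=A[p^\infty]$ and $\mathbb X=\mathcal X_k$. The point $x$ factors through a complete local ring of $\mathcal A$. So there is a nonunit $\varpi\mid p$ in $\mathcal O$ and a polarized isomorphism
$$\mathcal X\otimes\mathcal O/\varpi\cong\mathbb X\otimes_k\mathcal O/\varpi.\tag{4}$$

Let $\mathcal L(\mathcal X,\lambda)\subset\mathcal A^{\rm an}$ be the set of points of good reduction whose polarized $p$-divisible group is isomorphic to $(\mathcal X,\lambda)$ over $\mathcal O_F$, for some complete algebraically closed field $F$ over which the point is defined. Such points reduce into the leaf $\mathcal C\subset\mathcal A_k$ of $(\mathbb X,\lambda)$.

### 7.1. Non-supersingular reduction

Let $\mathrm{Ig}$ be the Igusa variety, which classifies points of $\mathcal A_k$ together with a polarized isomorphism of their $p$-divisible group with $\mathbb X$. It is a perfect scheme, and a profinite étale $\operatorname{Aut}(\mathbb X,\lambda)$-torsor over the perfection of $\mathcal C$ [CS, §4.3].

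Suppose $\mathbb X$ is not supersingular. Then $\mathcal C$ is irreducible, and the monodromy group of this torsor is all of $\operatorname{Aut}(\mathbb X,\lambda)$ [CO]. So $\mathrm{Ig}$ is integral.

**Proposition 7.1.** *There is a unique point $\zeta\in\mathcal L(\mathcal X,\lambda)$ that reduces to the generic point of $\mathcal C$. For each neighbourhood $U$ of $\zeta$, there is a nowhere dense closed $Z\subset\mathcal C$ such that every point of $\mathcal L(\mathcal X,\lambda)$ reducing outside $Z$ lies in $U$.*

*Proof.* Choose an affine open $\operatorname{Spec}R_0\subset\mathcal A$ that meets $\mathcal C$ in a nonempty closed subset $\mathcal C_0$. Let $\operatorname{Spec}R$ be the preimage of $\mathcal C_0$ in $\mathrm{Ig}$, and put $R^+=W(R)\widehat\otimes_{W(k)}\mathcal O$.

By (4) and the Serre–Tate theorem [Ka], the universal abelian scheme over $R^+/\varpi=R\otimes_k\mathcal O/\varpi$ has a unique formal lift to $R^+$ with $p$-divisible group $\mathcal X$. The polarization and level structure lift too. This gives a homomorphism $\iota:R_0\to R^+$.

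Lift a $k$-basis of $R$ to elements $b_i\in W(R)$. Every element of $R^+[1/p]$ is uniquely a sum $\sum c_ib_i$ with $c_i\to0$ in $\mathbb C_p$. The norm $\max|c_i|$ is multiplicative, because $R$ is a domain. Its pullback by $\iota$ is a point $\zeta\in\mathcal L(\mathcal X,\lambda)$ over the generic point of $\mathcal C$.

Now let $y\in\mathcal L(\mathcal X,\lambda)$ reduce into $\mathcal C_0$. An isomorphism $A_y[p^\infty]\cong\mathcal X_{\mathcal O_F}$, together with (4), defines a map $R\to\mathcal O_F/\varpi$. As $R$ is perfect, this lifts to a map $R^+\to\mathcal O_F$. By uniqueness in the Serre–Tate theorem, its composite with $\iota$ is $y$.

Let $f\in R_0\otimes\mathbb C_p$. If $\iota(f)=0$, then $|f(y)|=|f(\zeta)|=0$. Otherwise $\iota(f)=cf'$, where $|c|=|f(\zeta)|$ and $f'\in R^+$ has nonzero reduction $\bar f'\in R$. Since $R$ is integral over $k[\mathcal C_0]$, the element $\bar f'$ divides a nonzero function on $\mathcal C_0$. If $y$ reduces outside the zero set of that function, then $|f(y)|=|f(\zeta)|$.

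A basic neighbourhood of $\zeta$ is defined by finitely many functions $|f|$. This proves the second assertion, and uniqueness follows from it. ∎

A Hecke translate of $x$ with multiplier of class $u$ has polarized $p$-divisible group $(\mathcal X,u\lambda)$. Define $\mu_{x,u}$ to be the Dirac mass at the image in $\mathcal A_g^{\rm an}$ of the point $\zeta$ attached to $(\mathcal X,u\lambda)$. By uniqueness, this does not depend on the component $\mathcal A$. Theorem A and Proposition 7.1 now give Theorem C(2) for non-supersingular reduction.

### 7.2. Supersingular reduction

Let $I$ be the group of self-quasi-isogenies of $A_k$ that preserve $\lambda$ up to a scalar. It is an inner form of $G$ with $I(\mathbb A_f^p)=G(\mathbb A_f^p)$, and $I(\mathbb Q_p)$ acts on $\mathbb X$ by quasi-isogenies.

An element $h\in I(\mathbb A_f)$ defines an abelian variety in the isogeny class of $A_k$. Its prime-to-$p$ Tate module is $h^p\Lambda^p$, and its $p$-divisible group is identified with $\mathbb X$ by $h_p$. A unique positive rational multiple of $\lambda$ is principal on it. This polarization induces $\chi(h)\lambda$ on $\mathbb X$, for some $\chi(h)\in\mathbb Z_p^\times$.

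Lifting by means of $\mathcal X$ and (4) gives a point $\sigma(h)\in\mathcal A_g(\mathbb C_p)$. The map $\sigma$ is continuous, because an automorphism of $\mathcal X$ modulo $\varpi$ that is close enough to $1$ lifts modulo any given power of $p$. Both $\sigma$ and the square class of $\chi$ factor through the compact space
$$\mathcal Y=I^{\rm ad}(\mathbb Q)\backslash I^{\rm ad}(\mathbb A_f)/G(\widehat{\mathbb Z}^p).$$
Define $\mu_{x,u}$ to be the image under $\sigma$ of the normalized Haar measure on $\chi^{-1}(u)$.

The measure $\tau_a(x)$ is the law of $\sigma(\kappa a)$ for $\kappa\in G(\widehat{\mathbb Z}^p)$. By strong approximation, the automorphic characters on $\mathcal Y$ are those that factor through the square class of $\chi$. So a locally constant function on $\mathcal Y$ has the form $\psi\circ\chi+\varphi$, where $\psi(u)$ is its mean on $\chi^{-1}(u)$ and $\varphi$ is orthogonal to all automorphic characters.

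The adelic mixing theorem [GMO, §1] states that the matrix coefficients of such a $\varphi$ tend to $0$ as $a\to\infty$. The integral $\int\varphi(\kappa a)\,d\kappa$ is such a coefficient: pair the translate of $\varphi$ with the normalized indicator function of a small fixed neighbourhood of the base point. This completes the proof of Theorem C(2). ∎

## 8. Operators at $p$, and bad reduction

Call a sequence $\tau_n$ *admissible* if its multipliers are supported on a fixed finite nonempty set of primes $\Sigma$, and $\operatorname{gap}_\ell(\tau_n)\to\infty$ for every $\ell\in\Sigma$. For such a sequence we take $N$ prime to $\Sigma$.

In the notation of §1.2, the $\ell$-adic Tate module of a random point $A/H$ of $\tau(x)$ has basis
$$u_i'=\ell^{-e_i}u_i,\qquad v_i'=\ell^{e_i-s}v_i,\tag{5}$$
where $(u_i,v_i)$ is a Haar-random symplectic basis of $T_\ell A$.

**Lemma 8.1.** *Let $x\in\mathcal A_g(\mathbb C_p)$ and let $\tau_n$ be admissible. Then the measures $\tau_n(x)$ are tight, and all their limits are supported on the locus of good reduction.*

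*Proof.* Fix a smooth toroidal compactification over $W(k)$ [FC, Ch. IV]. Let $\Delta(y)\geq0$ be the valuation at $y$ of a local equation of the boundary. This function is continuous, its sublevel sets are compact, and it vanishes exactly on the locus of good reduction.

Let $P\cong\mathbb Z^r$ be the period lattice of the Raynaud uniformization of $y$. Let $Q$ be the positive definite form on $P$ given by the valuations of the periods. By the construction of the compactification, $Q$ is a fixed multiple of $\sum t_iQ_i$. Here the $t_i$ are the valuations of local equations of the boundary components, and the $Q_i$ are nonzero semidefinite integral forms. Hence
$$\Delta(y)\ll Q(w_1)+\dots+Q(w_r)$$
for any linearly independent $w_1,\dots,w_r\in P$.

Now let $(P,Q)$ belong to $x$, and let $\tau$ have multiplier $n$. The period lattice $P_H\supset P$ of $A/H$ carries the form $nQ$. Its completion at $\ell$ is the image of $T_\ell(A/H)$ under the rational extension of the surjection $T_\ell A\to P\otimes\mathbb Z_\ell$.

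The random Lagrangian $\langle u_1,\dots,u_g\rangle$ almost surely has image of finite index in $P\otimes\mathbb Z_\ell$. So for each $\varepsilon>0$ there is $c$, independent of $\tau$, such that with probability at least $1-\varepsilon$,
$$P_H\supset\Big(\prod_{\ell\in\Sigma}\ell^{\,c-e_g(\ell)}\Big)P .$$
On this event $\Delta(A/H)\ll\prod_{\ell\in\Sigma}\ell^{\,2c-\operatorname{gap}_\ell(\tau)}$, which tends to $0$ along the sequence. ∎

Fix a trivialization of $\mathbb Z_p(1)$. Let $\mathcal A_\infty^{\rm an}$ be the inverse limit of Berkovich spaces that adds a symplectic basis of $T_pA$. We use two results.

* The Hodge–Tate subspace $\operatorname{Lie}A\subset T_pA\otimes F$ defines a continuous map from $\mathcal A^{\rm an}_\infty$ to the Lagrangian Grassmannian. For bad reduction, it is the Hodge–Tate subspace of the $p$-divisible group of the Raynaud extension [Sc, §3.3].
* For complete algebraically closed $F$, the functor $\mathcal X\mapsto(T_p\mathcal X,\operatorname{Lie}\mathcal X\otimes F)$ is an equivalence from $p$-divisible groups over $\mathcal O_F$ to pairs consisting of a lattice and a subspace. It is compatible with duality [SW, Theorem B].

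**Lemma 8.2.** *Let $F$ be a complete algebraically closed extension of $\mathbb C_p$, with residue field $k'$ and a fixed lift $W(k')\to\mathcal O_F$. Let $f\in W(k')[[q_1-1,\dots,q_d-1]]$ be nonzero modulo $p$, let $\mathbf q\in(1+\mathfrak m_F)^d$, and let $\eta<1$. Then the proportion of $\xi\in\mu_{p^i}^d$ with $|f(\mathbf q\xi)|\le\eta$ tends to $0$ as $i\to\infty$.*

*Proof.* Apply the automorphism $q_j\mapsto q_jq_d^{p^{n_j}}$ $(j<d)$ of the torus, with $n_1\gg\dots\gg n_{d-1}\gg0$. Considering the lexicographically least monomial of $f$ modulo $p$, we see that we may assume $f(1,\dots,1,q_d)\not\equiv0\pmod p$. By Weierstrass preparation, $f$ is a unit times a monic polynomial in $q_d$, of some degree $e$. If $e=0$ there is nothing to prove.

Fix the first $d-1$ coordinates. The inequality $|f|\le\eta$ confines the last one to $e$ discs of radius $\eta^{1/e}<1$. Each such disc contains a bounded number of points of any coset of $\mu_{p^\infty}$. So the proportion is $O(p^{-i})$. ∎

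**Proposition 8.3.** *Suppose $\operatorname{gap}_p(\tau_n)\to\infty$. Suppose also that $x$ has good reduction or that $\tau_n$ is admissible. Then $\tau_n(x)\to\delta_{\rm Gauss}$.*

*Proof.* First apply the prime-to-$p$ part of $\tau_n$. This changes the pair $(T_pA,\operatorname{Lie}A)$ only by scaling the symplectic form by a unit. Then apply the $p$-part, and use the basis (5) to lift $\tau_n(x)$ to a measure $\nu_n$ on $\mathcal A_\infty^{\rm an}$. The locus of good reduction is compact and Hecke stable. By this or by Lemma 8.1, the $\nu_n$ are tight, and any limit $\nu$ is supported on that locus.

*The support of $\nu$.* Almost surely, $\operatorname{Lie}A$ has a basis of the form $v_i+\sum_jz_{ij}u_j$. The $z_{ij}$ are bounded in probability, uniformly in $n$. In the basis (5), the same subspace is spanned by the vectors
$$v_i'+\sum_jp^{e_i+e_j-s}z_{ij}u_j'.$$
We have $e_i+e_j-s\ge\operatorname{gap}_p(\tau_n)\to\infty$. So on the support of $\nu$, the Hodge–Tate subspace is spanned by the $v_i'$. By [SW], these points are ordinary, and the $v_i'$ span the Tate module of the multiplicative part.

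*Invariance of $\nu$.* The law of $(u,v)$ is invariant under $u\mapsto u+bv$ for integral symmetric matrices $b$. In the basis (5), this substitution has matrix $(p^{s-e_i-e_j}b_{ij})$. Hence $\nu$ is invariant under $u'\mapsto u'+bv'$ for every $b\in\operatorname{Sym}_g(\mathbb Q_p)$.

At a point of the support, this substitution is a quasi-isogeny that induces the identity on the multiplicative and étale parts. It therefore preserves the reduction. It multiplies the Serre–Tate coordinates $q_{ij}$ by the roots of unity corresponding to the classes $b_{ij}\in\mathbb Q_p/\mathbb Z_p$, up to a sign convention [Ka], [Ho].

*Conclusion.* Let $f$ be a function on an affine open of $\mathcal A$ that is nonzero modulo $p$, and let $\eta<1$. Let $Y$ be the set of points that reduce into this open set and satisfy $|f|\le\eta$. Average $1_Y$ over
$$b\in p^{-i}\operatorname{Sym}_g(\mathbb Z_p)/\operatorname{Sym}_g(\mathbb Z_p).$$
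By Lemma 8.2, applied to the Serre–Tate expansion of $f$, these averages tend to $0$ at every point of the support of $\nu$. Invariance and dominated convergence give $\nu(Y)=0$.

There are only countably many closed subsets of $\mathcal A_k$. So almost every point reduces to a generic point of the special fibre, and therefore lies over the Gauss point. ∎

**End of the proof of Theorem C.** Part (1) is contained in Proposition 8.3. It remains to treat $T_n$, which is a convex combination of Hecke operators of multiplier $n$.

At $p$, the type $(e_i)$ has weight $\ll p^{-2\sum_i(g-i+1)(s-e_i)}$, by the degree formula in §6. So $v_p(n)-\operatorname{gap}_p$ is bounded in probability. Modulo the centre there are only finitely many operators of degree at most a given bound, and their total weight in $T_n$ is $O(1/n)$. The two assertions on $T_n$ follow. ∎

**Proposition 8.4.** *Let $x$ have bad reduction. Let $\tau_n$ be admissible, with multipliers prime to $p$ and of class $u$. Then $\tau_n(x)\to\mu_{x^\natural,u}$.*

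*Proof.* Let $W\subset T_pA$ be the Tate module of the toric part. Then $W^\perp/W=T_pB$. The subspace $\operatorname{Lie}A$ is the preimage of $\operatorname{Lie}B$ in $W^\perp\otimes\mathbb C_p$. A symplectic splitting of $W\subset W^\perp\subset T_pA$ therefore identifies $(T_pA,\operatorname{Lie}A)$ with the corresponding pair for $x^\natural$. Let $(\mathcal X^\natural,\lambda^\natural)$ be the polarized $p$-divisible group of $x^\natural$.

The Hodge–Tate periods of the points of $\tau_n(x)$ thus lie in a single compact orbit of $\mathrm{Sp}_{2g}(\mathbb Z_p)$. By continuity, Lemma 8.1 and [SW], every limit $\nu$ of $\tau_n(x)$ is carried by $\mathcal L(\mathcal X^\natural,u\lambda^\natural)$. The corresponding leaf $\mathcal C$ is not supersingular.

Choose $\ell\in\Sigma$. Let $\beta$ be the cocharacter of the type $s=e_1=\dots=e_g=2$ at $\ell$, and fix $i$. For large $n$, (2) gives $\tau_n\le c_0\,\tau_n'\tau_{i\beta}$, where $\tau_n'$ is again admissible and of class $u$. Passing to the limit along a subsequence, we find a probability measure $\nu'$ on $\mathcal L(\mathcal X^\natural,u\lambda^\natural)$ with
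$$\nu\le c_0\int\tau_{i\beta}(y)\,d\nu'(y).$$

Let $Z\subset\mathcal C$ be closed and nowhere dense. The function $\tau_{i\beta}1_Z$ is constructible, so
$$\nu\{y:\ y\text{ reduces into }Z\}\le c_0\sup_{\bar y\in\mathcal C(k)}\tau_{i\beta}(\bar y)(Z).$$
The right side tends to $0$ as $i\to\infty$, by Proposition 6.3. Proposition 7.1 now shows that $\nu=\mu_{x^\natural,u}$. ∎

**Proof of Theorem D.** The operator $T_m^j$ is a convex combination of Hecke operators of multiplier $m^j$. For $\ell\mid m$, their types at $\ell$ are distributed as the Cartan projection of the $j$-th step of a random walk on $\mathrm{PGSp}_{2g}(\mathbb Q_\ell)$. The support of this walk is symmetric and generates a noncompact open subgroup. That subgroup contains the image of $\mathrm{Sp}_{2g}(\mathbb Q_\ell)$, so every simple root is unbounded on it.

By the law of large numbers [BQ, Theorem 10.9], the Cartan projection divided by $j$ then tends to a vector on which every simple root is positive. So $\operatorname{gap}_\ell\to\infty$ in probability for every $\ell\mid m$. Parts (1) and (2) follow from Proposition 8.3, Theorem C(2) and Proposition 8.4.

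For (3), fix $\ell\mid m$. By Proposition 7.1 and Theorem B, the mass outside a given neighbourhood is
$$\ll\mathbb E\big[(\deg a_\ell)^{-\delta}\big],$$
where $a_\ell$ is the random type at $\ell$. We may take $\delta\le1/2$. Let $\Xi$ be Harish-Chandra's spherical function. The value $\Xi(a)$ is the norm of $\tau_a$ in the regular representation. So $\Xi(a)\ge(\deg a)^{-1/2}$, and $\Xi(a)<1$ when $\deg a>1$. Since $\Xi$ is spherical, $\mathbb E[\Xi(a_\ell)]=\rho_0^{\,j}$ for some $\rho_0=\rho_0(g,m)<1$. By Jensen's inequality, the mass is $O(\rho_0^{2\delta j})$. ∎
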